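\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\title{Uniform ideal-adic semi-continuity of minimal log discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
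\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\begin{abstract}
We prove Musta\c{t}\u{a}'s conjecture on the ideal-adic semi-continuity of minimal log discrepancies in every dimension. The order of approximation is uniform on all quasi-\'etale quotients of klt singularities whose local volumes are bounded from below.
\end{abstract}

\maketitle

Whether an ideal is log canonical can be read off from a sufficiently high truncation of it. This theorem of Koll\'ar \cite{Kl08} and de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM10} led to the ascending chain condition (ACC) for log canonical thresholds on smooth varieties. Musta\c{t}\u{a} predicted that a truncation also determines the minimal log discrepancy.

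\begin{conjecture}[Musta\c{t}\u{a}, as stated in {\cite[Conjecture 1]{K12}}]\label{cnj:mld}
Take a pair $(X,\Delta)$, a closed subset $Z$ with ideal sheaf $\cI_Z$, and a formal product $\fa=\prod_j\fa_j^{r_j}$ of finitely many ideal sheaves with real $r_j>0$. For some integer $l$, every $\fb=\prod_j\fb_j^{r_j}$ with $\fa_j+\cI_Z^l=\fb_j+\cI_Z^l$ for all $j$ satisfies
\begin{align*}
\mld_Z(X,\Delta,\fa)=\mld_Z(X,\Delta,\fb).
\end{align*}
\end{conjecture}

Kawakita proved this for Kawamata log terminal (klt) triples \cite{K10} and for surfaces \cite{K12}, and Nakamura treated the toric case \cite{N16}. At a closed point of a fixed klt variety, the stronger form in which $l$ does not depend on the ideals is known for surfaces by Musta\c{t}\u{a} and Nakamura \cite{MN18} and for threefolds by Kawakita \cite{K23}, \cite{K24}. We settle the conjecture in full.

\begin{theorem}\label{thm:main}
Conjecture \ref{cnj:mld} holds. If $\dim X\ge2$ and the $r_j$ lie in a set $I$ satisfying the descending chain condition \textup{(}DCC\textup{)}, then $l$ can be chosen to depend only on $(X,\Delta)$ and $I$.
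\end{theorem}

In fact we allow the variety to vary. By the \textit{covering volume} of a klt singularity $x\in X$ we mean the largest local volume $\hvol(y,Y)$ of a germ such that $x\in X$ is, \'etale locally, the quotient of $y\in Y$ by a finite group acting freely in codimension one.

\begin{theorem}\label{thm:uniform}
Fix $n\ge2$, $\varepsilon>0$ and a DCC set $I$ of positive real numbers. There exists an integer $l$ with the following property. Let $x\in X$ be an $n$-dimensional klt singularity of covering volume at least $\varepsilon$, with maximal ideal $\fm$. Let $\Delta=\sum d_jD_j$ with effective $\bQ$-Cartier Weil divisors $D_j$, and let $\fa=\prod\fa_j^{r_j}$, where $d_j,r_j\in I$.
\begin{enumerate}
\item\label{itm:bounded}
If $(X,\Delta,\fa)$ is log canonical at $x$, then some divisor $E$ computing $\mld_x(X,\Delta,\fa)$ has $a_E(X)\le l$.
\item\label{itm:adic}
If $\fb=\prod\fb_j^{r_j}$ and $\fa_j+\fm^l=\fb_j+\fm^l$ for all $j$, then $\mld_x(X,\Delta,\fa)=\mld_x(X,\Delta,\fb)$.
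\end{enumerate}
\end{theorem}

Thus a single $l$, depending on $n$ and $I$, serves for all quotient singularities. For surfaces (\ref{itm:bounded}) is due to Han and Luo \cite{HL23}. Han, Liu and Luo \cite{HLL22} conjecture it without the assumption on the volume, and we do not reach that statement.

We pass to a limit of counterexamples as in \cite{dFM09}, \cite{Kl08}, and regard a divisor as a point over a field of Laurent series. These points may converge to a log canonical centre of the limit. After slicing, the centre is a closed point. We then magnify about it until we see a new variety $U$, asymptotic to the stable cone $C$ at the point. The local volume increases, so the process ends. This follows the picture of bubbling of K\"ahler--Einstein metrics by Sun \cite{Sun} and Odaka \cite{Od}. It remains to move a divisor from $U$ to $C$ without raising its log discrepancy. That step resembles the lower semi-continuity of minimal log discrepancies, of which proofs have recently been announced (see \cite{La26}, \cite{GNS26}). We need a version for sections over a discrete valuation ring, and we prove it directly by means of the free curves of Jovanovic, Lehmann and Riedl \cite{JLR}.

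The ground field $\Bbbk$ is algebraically closed of characteristic zero.

\begin{notation}
For pairs, triples, log discrepancies $a_E$ and $\mld_Z$ we follow \cite{K12}; lc stands for log canonical. The \textit{local volume} $\hvol(x,X,\Delta)$ of a klt pair is the infimum of $a_v(X,\Delta)^n\vol(v)$ over the valuations $v$ centred at $x$ \cite{Li18}. Valued fields have a real valuation, written $\ord$, and residue characteristic zero. A derivation $\partial$ of such a field is \textit{bounded} if $\ord\partial h\ge\ord h$ for all $h$. We write $K\langle y\rangle$ for the Tate algebra.

We fix a non-principal ultrafilter on $\bN$. The words ``almost all'', ``bounded'' and ``tends to'', applied to sequences, refer to it. The \textit{limit} of a sequence of valued fields is the ring of sequences whose orders are bounded from below, modulo those whose orders tend to $\infty$. It is a complete valued field, and bounded derivations pass to it. The limit of $\kappa_i((t))$ is $\kappa((t))$, where $\kappa$ is the ultraproduct of the $\kappa_i$.
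\end{notation}

We first list the main results on which we rely.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item\label{itm:acc}
\textup{(\cite{HMX14})} Given $n$ and a DCC set $I$, there exists $\eta>0$ as follows. Let $X$ be klt of dimension at most $n$ and let $B$ be a combination of effective $\bQ$-Cartier Weil divisors with coefficients in $I$. If $(X,(1-\eta)B)$ is lc, then so is $(X,B)$.
\item\label{itm:sdc}
\textup{(\cite{XZ21}, \cite{XZ25} and the references there)} The local volume of a klt pair is attained by a valuation $v$, unique up to scaling. It is quasi-monomial and its graded ring is finitely generated. The resulting degeneration of the pair is klt and has the same local volume, attained by the grading.
\item\label{itm:volume}
\textup{(\cite{LX19}, \cite{XZ21}, \cite{BL21})} The local volume is at most $n^n$, is multiplied by the degree under a quasi-\'etale Galois cover of germs, and is lower semi-continuous in the point.
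\item\label{itm:discrete}
\textup{(\cite[Theorems 1.1--1.3]{XZ24})} Consider the $n$-dimensional klt singularities with coefficients in a fixed finite set and local volume at least $\varepsilon$. Their local volumes form a finite set, their degenerations in \textup{(\ref{itm:sdc})} form a bounded family, and their minimal log discrepancies are bounded.
\item\label{itm:curves}
\textup{(\cite{Z06}, \cite{JLR})} A klt Fano variety is rationally connected. There is a morphism from a smooth projective curve to its smooth locus along which the tangent bundle is ample.
\end{enumerate}
\end{theorem}

The bound on the volume is used through the next lemma.

\begin{lemma}\label{lem:bounds}
Given $n\ge2$ and $\varepsilon$, there exists an integer $m$ such that every $n$-dimensional klt singularity $y\in Y$ with $\hvol(y,Y)\ge\varepsilon$, with Jacobian ideal $\fj$, satisfies the following.
\begin{enumerate}
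\item
$\mld_yY\le m$, and $m$ times any $\bQ$-Cartier Weil divisor is Cartier.
\item\label{itm:parameters}
There are $x_1,\ldots,x_n\in\fm_y$ such that $(x_1,\ldots,x_n)$ and $\fj+(x_3,\ldots,x_n)$ have colength at most $m$.
\item\label{itm:jacobian}
There is $h\in\fj$ such that $(Y,m^{-1}\Div h)$ is lc.
\end{enumerate}
\end{lemma}

\begin{proof}
The index of a divisor is at most $n^n/\varepsilon$ by Theorem \ref{thm:known}(\ref{itm:volume}), and $\mld_yY$ is bounded by Theorem \ref{thm:known}(\ref{itm:discrete}). The other assertions hold on the bounded family of degenerations by noetherian induction. Approximating the minimiser by a divisor, we realise the degeneration of $Y$ as a flat $\bQ$-Gorenstein family over $\bA^1$ with a section. The relative Jacobian ideal commutes with base change. Hence the assertions pass to $Y$ by the semi-continuity of colengths and inversion of adjunction.
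\end{proof}

\begin{lemma}\label{lem:reduction}
Theorems \ref{thm:main} and \ref{thm:uniform} follow from Theorem \ref{thm:uniform}\textup{(\ref{itm:bounded})} for trivial $\fa$.
\end{lemma}

\begin{proof}
In Theorem \ref{thm:uniform} we have $\mld_xX\le m$, and we may discard the $\fa_j$ which are trivial at $x$. If the triple is lc, then $r_j\le m$. Replace $\fa_j^{r_j}$ by the divisors of $m+1$ general elements of $\fa_j$, each with coefficient $r_j/(m+1)<1$. A log resolution shows that the minimal log discrepancy is unchanged and that a divisor computing the new one computes the old one. This gives (\ref{itm:bounded}).

For (\ref{itm:adic}), suppose that $(X,\Delta,\fa)$ is lc at $x$. Take $\eta<1$ as in Theorem \ref{thm:known}(\ref{itm:acc}), which extends to ideals through general elements. The triple $(X,(1-\eta/2)\Delta,\prod(\fb_j+\fm^l)^{(1-\eta/2)r_j})$ is klt at $x$. Apply repeatedly the summation formula $\cJ((\fb+\fc)^r\cdot\ast)=\sum_{\lambda+\mu=r}\cJ(\fb^\lambda\fc^\mu\cdot\ast)$ for multiplier ideals \cite{JM08}. We obtain $\lambda_j+\mu_j=(1-\eta/2)r_j$ such that $(X,(1-\eta/2)\Delta,\prod\fb_j^{\lambda_j}\fm^{l\mu_j})$ is klt at $x$. Then $\mu_j<m/l$, so $\lambda_j\ge(1-\eta)r_j$ for $l$ large in terms of $m$ and $I$. Thus $(X,\Delta,\fb)$ is lc. By symmetry we may assume that both triples are lc. The divisor $E$ given by (\ref{itm:bounded}) for $\fa$ has bounded $\ord_E\fa_j$. After enlarging $l$ we get $\ord_E\fb_j=\ord_E\fa_j$, so $\mld_x(X,\Delta,\fb)\le\mld_x(X,\Delta,\fa)$. Exchanging $\fa$ and $\fb$ gives equality.

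Theorem \ref{thm:main} is trivial for curves. In higher dimension we may remove the non-lc locus of $(X,\Delta)$, since both sides are $-\infty$ if $Z$ meets it. We cover the rest by finitely many affine open subsets and take $\bQ$-factorial dlt modifications \cite[Corollary 1.36]{Kl13}. So we may assume that $X$ is $\bQ$-factorial and klt. Its local volumes have a positive lower bound by Theorem \ref{thm:known}(\ref{itm:volume}). By (\ref{itm:adic}), one $l$ makes the two triples have the same $\mld_x$ at all closed $x\in Z$. Finally, the minimal log discrepancy of an lc triple at the generic point of a subvariety $V$ is $\mld_x-\dim V$ for general $x\in V$ \cite[Proposition 2.1]{A99}.
\end{proof}

We shall measure log discrepancies by derivations.

\begin{lemma}\label{lem:derivation}
Let $(X,B)$ be an $n$-dimensional pair and $\sigma$ a generator of $\cO_X(mK_X)$. Let $p$ be a point of $X$ with values in a valued field, whose valuation is trivial on $\Bbbk$ and has a centre on $X$. Let $\partial_1,\ldots,\partial_n$ be bounded $\Bbbk$-derivations with $\partial_1p\wedge\cdots\wedge\partial_np\neq0$, and let $\delta$ be the value of $\sigma$ on the $m$-th power of this product. Then on a log resolution with simple normal crossing divisor $\sum E$,
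\begin{align*}
m^{-1}\ord\delta-\ord_pB\ge\sum a_E(X,B)\ord_pE.
\end{align*}
\end{lemma}

\begin{proof}
The point $p$ lies over the generic point of $X$. Take coordinates $z_1,\ldots,z_n$ adapted to $\sum E$ at its centre on the resolution. Then $\sigma$ is $\bigl(\bigwedge dz_\alpha/z_\alpha\bigr)^m$ times a function whose divisor is at least $m\sum a_E(X)E$, and $\ord(\partial z_\alpha/z_\alpha)\ge0$.
\end{proof}

For the next definition we fix a bound on the dimension, a positive integer $m$ and positive real numbers $r_1,\ldots,r_k$. We choose rational numbers $s_j$ with $(1-\eta)r_j\le s_j<r_j$, where $\eta<1$ is given by Theorem \ref{thm:known}(\ref{itm:acc}) for $\{r_1,\ldots,r_k\}$.

\begin{definition}\label{def:system}
Let $K=\kappa((t))$ with $\kappa$ algebraically closed, and $y=(y_1,\ldots,y_N)$.
\begin{enumerate}
\item
A \textit{system} $\Phi=(F,f,\tau)$ of dimension $n$ consists of a finite tuple $F$ in $K\langle y\rangle$, elements $f_1,\ldots,f_k\in K\langle y\rangle$, and a symmetric tensor $\tau\in\bigl(\bigwedge^n\bigoplus K\langle y\rangle\partial/\partial y_\alpha\bigr)^{\otimes m}$. We require that the contraction of $\tau$ with the differential of each member of $F$ vanish modulo $(F)$. The \textit{entries} of $\Phi$ are the members of $F$, the $f_j$ and the coefficients of $\tau$.
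\item
A \textit{fat arc} of $\Phi$ is a zero $p\in\lambda[[t]]^N$ of $F$, for a field $\lambda\supset\kappa$, with the following properties. At $p$, the matrix $\partial F/\partial y$ has rank $N-n$, and $\tau$ and the $f_j$ are non-zero. Moreover $\partial_1p\wedge\cdots\wedge\partial_np\neq0$ for some $\kappa$-derivations of $\lambda$, acting on coefficients. Then $(\partial_1p\wedge\cdots\wedge\partial_np)^{\otimes m}=\delta\tau(p)$ for a scalar $\delta$. Minimising over the derivations, we set
\begin{align*}
A(p):=m^{-1}\min\ord\delta,\qquad a(p):=A(p)-\sum r_j\ord f_j(p).
\end{align*}
We call $p$ \textit{divisorial} if $\lambda$ is algebraically closed of transcendence degree $n$ over $\kappa$.
\item
$\Phi$ is \textit{klt} at a zero $p\in\lambda[[t]]^N$ of $F$ if $\lambda((t))[[y-p]]/(F)$ is normal of dimension $n$, $\tau$ vanishes at no regular point of its spectrum, the $f_j$ are non-zero on it, and it is klt with the boundary $\Delta:=\sum s_j\Div f_j$. This concerns only the Taylor expansions at $p$, and is invariant under field extension.
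\item
Systems $\Phi_i$ over $\kappa_i((t))$ \textit{converge} to a system $\Phi$ over the limit field if their entries converge coefficientwise, have orders bounded from below, and have bounded degree modulo each power of $t$.
\end{enumerate}
\end{definition}

For divisorial $p$, the number $A(p)$ is computed by any basis of the $\kappa[[t]]$-derivations of $\lambda[[t]]$. So we are free to change the coefficient field $\lambda\supset\kappa$. The heart of the paper is the following.

\begin{proposition}\label{prp:limit}
Let systems $\Phi_i=(F_i,f_i,\tau_i)$ converge to $\Phi$, and let $p_i$ be divisorial fat arcs of $\Phi_i$ with limit $p$. Suppose that $\Phi$ is klt at $p$ and that $a(p_i)$ is bounded from above. Then $\Phi$ has a fat arc $q$ such that, for almost all $i$ and all $j$,
\begin{align*}
a(q)\le a(p_i),\qquad\ord f_j(q)\le\ord f_{ij}(p_i).
\end{align*}
\end{proposition}

Both its proof and its application use slices. Let $\kappa'\supset\kappa$ be algebraically closed, $s\in\kappa'\setminus\kappa$, $c\in\kappa[t]$ and $e\ge0$. The \textit{slice} $y_1=c+t^es$ of $\Phi$ is the system of dimension $n-1$ over $\kappa'((t))$ obtained by this substitution, after contracting every factor of $\tau$ with $dy_1$.

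\begin{lemma}\label{lem:slice}
\begin{enumerate}
\item\label{itm:slice.arc}
A fat arc $q'$ of the slice gives a fat arc $q$ of $\Phi$ with $A(q)\le A(q')+e$. A divisorial fat arc $p$ of $\Phi$ with $y_1(p)=c+t^es$ gives a divisorial fat arc $p'$ of the slice over $\kappa'=\overline{\kappa(s)}$, with $A(p)=A(p')+e$.
\item\label{itm:slice.klt}
Suppose that Taylor expansions $(F,f,\tau)$ in $L[[Y]]$ are klt. Suppose that there are a derivation $\partial$ of $L$ and $b\in L^N$ with $b_1\neq0$ such that $\partial h=\sum b_\alpha\,\partial h/\partial Y_\alpha$ for every entry $h$. Then the slice $Y_1=0$ is klt.
\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{itm:slice.arc}), take one derivation with $\partial_1s=1$ and the others over $\kappa'$. For (\ref{itm:slice.klt}), the derivation $b_1^{-1}(\sum b_\alpha\partial/\partial Y_\alpha-\partial)$ kills the entries and sends $Y_1$ to $1$. By Zariski's lemma \cite[Theorem 30.1]{Ma86}, $L[[Y]]/(F)=R[[Y_1]]$, where $R$ is its kernel. The ring $R$ contains the $f_j$ and is isomorphic to the ring of the slice. So the slice is normal, the contracted tensor has no zero on its regular locus, and the pair is klt.
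\end{proof}

\begin{lemma}\label{lem:deduction}
Proposition \ref{prp:limit} implies Theorem \ref{thm:uniform}\textup{(\ref{itm:bounded})} for trivial $\fa$.
\end{lemma}

\begin{proof}
Suppose that there are lc germs $x_i\in(X_i,B_i)$ as in the theorem on which every divisor computing the minimal log discrepancy has $a_E(X_i)>i$. We may write $X_i=Y_i/G_i$ with $Y_i$ as in Lemma \ref{lem:bounds}. The pull-back of $B_i$ is $\sum_jr_{ij}\Div f_{ij}$ with non-units $f_{ij}$ and $r_{ij}\in m^{-1}I$, and $\sum_jr_{ij}\le m$. Passing to a subsequence, we may assume that the number of terms is constant and that $r_{ij}$ is non-decreasing in $i$ with limit $r_j$. We use these $r_j$ and $m$ in Definition \ref{def:system}, and often omit the index $i$.

\textit{Step} 1. We construct the systems. Let $E$ compute $\mld_x(X,B)$. Its complete local ring is $\Bbbk(E)[[\pi]]$. Substituting $\pi=st$ gives an arc of $X$ with coefficients in $\lambda=\overline{\Bbbk(E)(s)}$. It lifts to $Y$ over $\lambda[[t^{1/|G|}]]$, and a generator of the Galois group acts on the lift by some $g\in G$.

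Write $\hat{\cO}_Y=\Bbbk[[y_1,\ldots,y_N]]/(F)$ minimally. Since $Y$ is Cohen--Macaulay of multiplicity at most $m$, we may assume that $N$ and the number of equations are constant. Lift the $f_j$ and a generator $\tau$ of $\cO_Y(-mK_Y)$ to $\Bbbk[[y]]$. We choose the $y_\alpha$, the members of $F$, the $f_j$ and $\tau$ to be eigenvectors of $g$. Along the lifted arc, $y_\alpha=t^{\beta_\alpha}z_\alpha$ with $z_\alpha\in\lambda[[t]]$, where $0<\beta_\alpha\le1$ is determined by the eigenvalue. Make this substitution, and divide each of these equations, functions and the tensor by the $t^\beta$ with $0\le\beta<1$ which makes its exponents integral. We obtain a system over $\Bbbk((t))$ in the variables $z$, with a divisorial fat arc.

Conversely, every fat arc $q$ of this system gives an arc of $X$ through $x$ with integral exponents. The numbers $A(q)$ and $\ord f_j(q)$ differ from the corresponding orders in Lemma \ref{lem:derivation} by constants which are independent of $q$ and bounded in $i$. For the arc made from $E$, those orders are $a_E(X)$ and $\ord_Ef_j$.

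Renumber so that the residues of $z_1,\ldots,z_d$ along this arc form a transcendence basis of the field generated by the residues of all $z_\alpha$. We may assume that $d$ is constant. Choose the coefficient field to contain $z_1,\ldots,z_d$, and slice in these variables with $e=0$. The constant terms $c_\alpha$ of the other $z_\alpha$ lie in $\kappa_i=\overline{\Bbbk(z_1,\ldots,z_d)}$, and we substitute $z_\alpha=c_\alpha+tz'_\alpha$. Call the resulting system and arc $\Phi_i$ and $p_i$. Every series obtained in this way has degree at most $l+O(1)$ modulo $t^l$. This includes the coefficients which express the contractions of $\tau$ in terms of $F$. Hence the $\Phi_i$ converge to a system $\Phi$. The $a(p_i)$ are bounded from above, because $\mld_x(X,B)\le m$ and $r_{ij}\le r_j$.

\textit{Step} 2. We show that $\Phi$ is klt at $p=\lim p_i$. Let $\bL_i$ be the completed algebraic closure of $\lambda_i((t))$, with limit $\bL$. By Lemma \ref{lem:bounds}(\ref{itm:parameters}), $\hat{\cO}_{Y_i}$ is free of bounded rank over $\Bbbk[[x_1,\ldots,x_n]]$. Substitute $x=x(p_i)+tx'$ in its multiplication table. In the limit we get a finite free $\bL\langle x'\rangle$-algebra $R$. Every sequence of elements of $\hat{\cO}_{Y_i}$ has a limit in $R$, and identities with boundedly many terms persist.

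The Jacobian ideal of $Y_i$ contains monic polynomials of degree at most $m$ in $x_1$ and in $x_2$ over $\Bbbk[[x_3,\ldots,x_n]]$. So the Cohen--Macaulay ring $R$ is regular in codimension one, hence normal. The maximal minors of the Jacobian matrix of any $N-n$ equations form a section of $\cO_{Y_i}(-K_{Y_i})$, whose $m$-th power is a multiple of $\tau$. Thus the limit of $\tau$ has no zero on the regular locus of $R$.

We claim that if $(Y_i,\sum c_j\Div h_{ij})$ is lc for almost all $i$, with fixed $c_j>0$, then the limits $h_j$ are non-zero-divisors and $(\Spec R,\sum c_j\Div h_j)$ is lc. Suppose that a divisor on a log resolution \cite{T08} has negative log discrepancy. Take a small polydisc at a general point of it, and shrink the radius in the normal direction. This gives a point of $R$ with values in $\bL\langle s_1,\ldots,s_n\rangle$ at which $m^{-1}\ord\delta-\sum c_j\ord h_j<0$, for the Gauss valuation and the derivations $\partial/\partial s_\alpha$. Such a point exists also if some $h_j$ vanishes on a component, with $\ord h_j=\infty$. The discriminant of $R$ over $\bL\langle x'\rangle$ is non-zero there. Approximating the $x'$-coordinates by polynomials over $\bL_i$ and applying Hensel's lemma, we obtain points of $Y_i$ with the same inequality. This contradicts Lemma \ref{lem:derivation}.

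By the claim and Lemma \ref{lem:bounds}(\ref{itm:jacobian}), $R$ is klt. By the claim with $s_j<c_j<r_j$, it is klt with the boundary $\sum s_j\Div f_j$. Now expand the unsliced systems at $p_i$ by $z=z(p_i)+tY$, and take the limit. Over $\bL$, and up to rescaling the variables and the entries, the result is a presentation of the completion of $R$ at $p$. So it is klt. For $\partial=\partial/\partial z_1,\ldots,\partial/\partial z_d$, the identities in Lemma \ref{lem:slice}(\ref{itm:slice.klt}) hold for each $i$ with $b=t^{-1}\partial z(p_i)$, and so they hold in the limit. Slicing $d$ times, we see that $\Phi$ is klt at $p$.

\textit{Step} 3. We carry the arc $q$ of Proposition \ref{prp:limit} back to $X_i$. Choose $N-n$ equations and a maximal minor of their Jacobian matrix which is non-zero at $q$. Let $\omega$ be the product of the differentials of the remaining variables. Fix $l\gg0$, and let $V$ be the variety over $\kappa$ whose generic point is given by the coefficients of $q$ modulo $t^l$. It records the congruence $F(q)\equiv0$ and the orders of the minor, of the $f_j$ and of $\tau$. It also records the first non-zero coefficient of $q^*\omega$, a differential form on $V$. These are finitely many algebraic conditions, so they hold on varieties $V_i$ over $\kappa_i$ for almost all $i$. Hensel's lemma at the generic point of $V_i$ gives a zero $q_i$ of the chosen equations of $\Phi_i$ with the same orders, at which all the equations have order at least $l/2$.

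Regard $q_i$ as a point in the $y$-space. For a linear form $\ell$ in $y$, the characteristic polynomial of $\ell$ over $\Bbbk[[x_1,\ldots,x_n]]$ gives an element of the ideal of $Y_i$. Its value at $q_i$ is $\prod\ell(q_i-q')$, taken over the at most $m$ points $q'$ of $Y_i$ with the same $x$-coordinates. Taking $\ell$ general, we find a point $q'$ with $\ord(q_i-q')\ge l/2m$. In a ball about $q_i$ of radius independent of $i$ and $l$, the chosen equations define an $n$-dimensional polydisc. It meets $Y_i$, which has pure dimension $n$, so it lies in $Y_i$. Hence $q_i$ is a fat arc of $\Phi_i$.

Since $r_{ij}\le r_j$, the two inequalities in Proposition \ref{prp:limit} give
\begin{align*}
A(q_i)-\sum r_{ij}\ord f_{ij}(q_i)\le A(p_i)-\sum r_{ij}\ord f_{ij}(p_i).
\end{align*}
By Lemma \ref{lem:slice}(\ref{itm:slice.arc}), $q_i$ gives an arc of $X_i$ through $x_i$. On a log resolution, it meets a component $E'$ of the fibre over $x_i$ with order at least one. By Lemma \ref{lem:derivation}, $E'$ computes $\mld_{x_i}(X_i,B_i)$. Moreover $\ord_{E'}B_i$ is at most the order of $B_i$ along the arc, which is bounded. So $a_{E'}(X_i)$ is bounded, a contradiction.
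\end{proof}

It remains to prove Proposition \ref{prp:limit}. Give the variables $y_\alpha$ positive integral weights $w_\alpha$, and give $\partial/\partial y_\alpha$ the weight $-w_\alpha$.

\begin{definition}
A \textit{cone} is a system $\Phi_0$ which is klt at the origin, whose equations, functions and tensor are homogeneous, and such that $\bG_m$ acts faithfully on $C:=V(F_0)$. Every entry has a weight: that of a coefficient of $\tau_0$ is dictated by $\tau_0$, and a zero equation has weight $0$. In a system of the same shape, a term of an entry is \textit{lower} or \textit{higher} according as its weight is less or greater than that of the corresponding entry of $\Phi_0$.

A \textit{deformation} of $\Phi_0$ is a system $\Psi$ such that $\Psi-\Phi_0$ has only lower terms and $U:=V(F)\subset\bA^N$ has dimension $n$. A \textit{lower change} is a composite of operations of two kinds. The first replaces a coordinate $y_\alpha$ by $y_\alpha$ plus a polynomial of smaller weight, transforming $\tau$ as a tensor. The second adds to an entry of weight $D$ the product of an equation of weight $D'$ and a polynomial of weight less than $D-D'$.
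\end{definition}

Write $\Phi[u]$ for the result of replacing each entry $h$ of weight $D$ by $u^{-D}h(u^wy)$. The weight of $\tau_0$ is $-mA_0$, where $A_0$ is the log discrepancy of the grading on $C$. If $p$ is a fat arc of $\Phi[t^e]$, then $t^{ew}p$ is a fat arc of $\Phi$, and
\begin{align}\label{eqn:slope}
a(t^{ew}p)=a(p)+ea_0,\qquad a_0:=A_0-\sum r_j\wt f_{0j}\ge0.
\end{align}
The last inequality holds because $(C,\sum r_j\Div f_{0j})$ is lc by the choice of the $s_j$.

For a deformation $\Psi$, the leading forms of $(F)$ generate the prime ideal $(F_0)$, by dimension. So homogenising with a variable $u$ of weight one gives a flat family $\cU\to\bA^1_u$ with fibres $U$ and $C$. It is normal. The tensor obtained from $\tau$ by multiplying each factor by $\partial/\partial u$ has no zero at the smooth points of $C$. Being homogeneous, it generates $\cO_\cU(-mK_\cU)$. By inversion of adjunction $(\cU,C+\Delta)$ is purely log terminal, and $\Psi$ is klt at every point.

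We call a cone \textit{stable} if a split torus containing $\bG_m$ acts diagonally, with the equations, functions and tensor as eigenvectors, and the following holds. The local volume of $(C,\Delta)$ is attained by the grading $\wt_\xi$ for a real coweight $\xi$, and the weight of any monomial compares with that of any entry in the same way for $\xi$ as for $w$. Volumes are computed over $\bar{K}$. By uniqueness, the minimiser at a $K$-point is defined over $K$.

\begin{lemma}\label{lem:cone}
Let $\Phi$ be klt at the origin. Adjoin suitable polynomials as new coordinates, adjoin polynomial combinations of the equations to $F$, and add such combinations to the other entries. Then there is a cone $\Phi_0$ such that $\Phi-\Phi_0$ has only higher terms. If $\Phi$ has polynomial entries, we can take $\Phi_0$ stable and of the same local volume. For every fat arc $q_0$ of $\Phi_0$ and $e\gg0$, $\Phi[t^e]$ has a fat arc $q$ with $a(q)=a(q_0)$.
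\end{lemma}

\begin{proof}
In the polynomial case let $v$ be the minimiser. In general let $v$ be a Koll\'ar component of the complete local pair, whose graded ring defines a klt cone; see \cite[Lemma 1]{X14} and \cite[Section 2.4]{LX20}. Those arguments use only resolution, relative vanishing and the relative minimal model program, which are available over complete local $\bQ$-algebras by \cite{T08}, \cite{Mu21}, \cite{LM22}.

Adjoin polynomials whose initial forms generate the graded ring, and weight the coordinates by $v$; a coordinate which vanishes identically receives the weight of another one. Adjoin equations so that their initial forms generate the initial ideal. Represent the other entries by series whose lowest weight is their value under $v$. The coefficient of $\tau$ at $\bigotimes_\nu\bigwedge_{\alpha\in I_\nu}\partial/\partial y_\alpha$ has value at least
\begin{align}\label{eqn:coefficient}
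\sum_\nu\sum_{\alpha\in I_\nu}v(y_\alpha)-ma_v,
\end{align}
where $a_v$ is the log discrepancy without boundary. Equality holds when each $I_\nu$ has algebraically independent initial forms. So $\tau$ extends to a generator on the Rees family, and restricts to a generator $\tau_0$ on the cone. This defines $\Phi_0$. For the minimiser, the value group is the character lattice of a torus, and $\xi$ is injective on it. We take for $w$ a primitive coweight whose direction is close to $\xi$. The cone is then stable.

The family $V(F[u])$ is flat along $u=0$, hence smooth over the $u$-line at $(q_0,0)$. The implicit function theorem extends $q_0$ to a convergent section $q(u)$ on which $n$ \'etale coordinates are constant. Take $q=q(t^e)$.
\end{proof}

The next lemma makes the process of magnification terminate.

\begin{lemma}\label{lem:rigid}
Let $\Psi$ be a deformation of a stable cone $\Phi_0$, and $P\in U(K)$. Then $\hvol(P,U,\Delta)\ge\hvol(0,C,\Delta)$. If equality holds, then a lower change over $K$ takes $\Psi$ to $\Phi_0$ and $P$ to the origin.
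\end{lemma}

\begin{proof}
Let $v$ be the minimiser at $P$. Normalise $v$ and $\wt_\xi$ to have log discrepancy one for the pairs. Let $\fa_\gamma=\{v\ge\gamma\}\subset\cO(U)$ and $\fc_\gamma=\{\wt_\xi\ge\gamma\}\subset\cO(C)$. Let $\fb_\gamma$ be the ideal of leading forms of $\fa_\gamma$, which has the same colength. The restriction theorem \cite[Theorem 9.5.13]{L04} for $C\subset\cU$ shows the following.
\begin{enumerate}
\item[($\ast$)]
A non-zero homogeneous element of $\cJ(C,\Delta,\fb_e^{c/e})$ is the leading form of an element of $\cJ(U,\Delta,\fa_e^{c/e})$, and the latter has $v>c-1$.
\end{enumerate}
In particular $\lct(\fb_\bullet)\le1$. Let $v'$ compute this threshold \cite{X20}, with $v'(\fb_\bullet)=1$. Then $a_{v'}(C,\Delta)\le1$ and $\vol(v')\le\vol(v)$, which proves the inequality. Suppose that equality holds. Then $v'=\wt_\xi$ by uniqueness, $\lct(\fb_\bullet)=1$, $\fb_\gamma\subset\fc_\gamma$ and $\dim\fc_e/\fb_e=o(e^n)$.

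We show that $\fb_\gamma=\fc_\gamma$. Let $h\in\fc_\gamma$ be homogeneous and $0<c<\gamma+1$. Suppose that $h\notin\cJ(C,\Delta,\fb_e^{c/e})$ for all $e\in\bN$. Take divisorial valuations $v_e$ at the vertex with
\begin{align*}
a_{v_e}(C,\Delta)+v_e(h)\le(c/e)v_e(\fb_e),\qquad\min_\alpha v_e(y_\alpha)/\xi_\alpha=1.
\end{align*}
Since $v_e\ge\wt_\xi$ and $\lct(\fb_\bullet)=1$, the left-hand side is at least $1+\gamma$. So $v_e(\fb_e)\ge(1+2\epsilon)e$ for a fixed $\epsilon>0$. On the other hand $v_e(\fb_e)\le ev_e(\fb_1)=O(e)$, so $a_{v_e}(C,\Delta)$ is bounded. By the Izumi inequality \cite{Li18}, $\{v_e\ge\epsilon e\}$ has colength at least a fixed positive multiple of $e^n$. Choose $\alpha$ attaining the minimum above. For large $e$, multiplication by $y_\alpha^{\lceil e/\xi_\alpha\rceil}$ gives a map $\cO(C)\to\fc_e/\fb_e$ whose kernel lies in $\{v_e\ge\epsilon e\}$. This is a contradiction. As $v$ takes only finitely many values below $\gamma$, ($\ast$) with $c$ close to $\gamma+1$ gives $h\in\fb_\gamma$.

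Hence after a lower change of coordinates, $v(y_\alpha)\ge\xi_\alpha$ for all $\alpha$, and $P$ is the origin. Every function on $U$ has value at most the $\xi$-weight of its leading form. Applying this to the $f_j$ and using the normalisation, we get $a_v(U)\le a_{\wt_\xi}(C)$. Applying it to a coefficient of $\tau$ and using (\ref{eqn:coefficient}), we get the opposite inequality. Therefore every entry of $\Psi$, as a function on $U$, has value at least the $\xi$-weight of the corresponding entry of $\Phi_0$. So does the difference of the two entries. This difference has only lower terms, so it vanishes on $U$ by stability. It follows that $(F)=(F_0)$, and that the differences can be removed by a lower change.
\end{proof}

We now move a fat arc from a deformation to the cone.

\begin{lemma}\label{lem:move}
Let $\Psi$ be a deformation of a cone $\Phi_0$ of dimension $n\ge1$. For every fat arc $p$ of $\Psi$, there is a fat arc $q$ of $\Phi_0$ with $a(q)\le a(p)$.
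\end{lemma}

\begin{proof}
We work on $\cU$, with the homogenised entries. Choose $n$ coordinates $x$ such that a maximal minor of $\partial F/\partial y$ in the other variables is non-zero on $C$. Let $\tau_x$ be the coefficient of $\tau$ at $(\bigwedge\partial/\partial x)^{\otimes m}$. Let $J$ be the product of the minor, $\tau_x$ and the $f_j$. The form $\sigma=(dx\wedge du)^m/\tau_x$ generates $\cO_\cU(mK_\cU)$ and has weight $mA_1$, where $A_1=A_0+1$. On $n+1$ tangent vectors it takes the value
\begin{align*}
\delta=\det(\partial x,\partial u)^m/\tau_x.
\end{align*}
The quotient $\bar{U}=(\cU\setminus0)/\bG_m$ is a klt Fano variety.

\textit{Step} 1. We make the coefficients algebraic. We may assume that they generate a $\kappa[t]$-subalgebra $R$ of $\kappa[[t]]$. There is a non-zero $\theta\in R$ such that the properties above hold for all fibres over $R[\theta^{-1}]$, with a simultaneous log resolution. Since $(\cU,C)$ is purely log terminal and $J|_C\neq0$, there is $c\in\bN$ such that $(\sigma/u^m)^c/J$ is a regular relative logarithmic pluri-form on the resolution. We clear powers of $\theta$ on finitely many charts and argue as in Lemma \ref{lem:derivation}. We obtain $c'$ such that
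\begin{align}\label{eqn:plt}
\ord J\le c(\ord\delta-m\ord u)+c'\ord\theta
\end{align}
for every integral point of this family over a valued field with $\theta\neq0$, and all bounded $R$-derivations with $\delta\neq0$.

Fix $l\gg0$. By Greenberg's theorem \cite{G66}, the inclusion of $R$ is congruent modulo $t^l$ to a $\kappa[t]$-homomorphism into the ring of algebraic power series. By the implicit function theorem, $p$ persists with the same $A(p)$ and $\ord f_j(p)$. Until Step 5 we work with this approximation. It is defined over the function field of a smooth projective $\kappa$-curve $T$, and $t$ is a parameter at a point $o\in T$.

\textit{Step} 2. We construct very positive curves of fixed genus. Take a smooth projective model $W\to T$ whose generic fibre resolves $\bar{U}$. We make the fibre over $o$ and the divisors of $\tau$, the $f_j$ and the non-zero $y_\alpha$ have simple normal crossing support. The arc $p$ meets exactly one component $G$ of this fibre, of multiplicity one. After finitely many blow-ups along the intersections of $G$ with the other components, it meets no component but $G$. Then on the chart $u=1$,
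\begin{align*}
\ord_Gy_\alpha\ge0,\qquad\ord_Gf_j=\ord f_j(p),\qquad\ord_G\tau^{-1}\le mA(p).
\end{align*}
We replace $T$ by a curve transversal to $G$ at a general point, so that there is a section through that point. The general fibre is rationally connected. By \cite{KMM92} we may take the section to have a globally generated normal bundle with $H^1=0$.

Choose a line bundle $\cL$ on $W$ which agrees with $\cO_{\bar{U}}(1)$ outside exceptional and vertical divisors. We arrange that $y_\alpha$ and $u$ are sections of $\cL^{w_\alpha}$ and $\cL$, with $u|_G\neq0$. The $\bG_m$-torsor of $\cL$ maps birationally to $\cU$. On the smooth locus of $W\to T$, its invariant vertical vector fields form a bundle $\cT$ of rank $n+1$, the Atiyah extension of $T_{W/T}$ by $\cO$. The form $\sigma$ gives an isomorphism $(\det\cT)^m\simeq\cL^{mA_1}$ outside a reduced divisor $\Sigma$ whose components are exceptional or vertical.

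Take a very ample sum of general points of $T$. In each fibre over it, Theorem \ref{thm:known}(\ref{itm:curves}) gives a curve in the smooth locus of $\bar{U}$ with ample tangent bundle. Passing to a common cover, we give all of them the same source $\Gamma_1$. We use Mori's method: reduce modulo a prime, compose with a high power of the Frobenius endomorphism, and lift back, as we may because $H^1=0$. It turns any bundle ample along the curve into one whose quotient line bundles all have degree as large as we please. We apply it first to move the curves off $\Sigma$. Then $\cT$ is ample on them, since it is an extension of an ample bundle by $\cO$ which does not split, as $\deg\cL>0$. We apply the method again, to $\cT$. The curves obtained are called teeth.

Fix a very ample reduced divisor on $\Gamma_1$. With the divisor chosen on $T$, it defines a grid in $\Gamma_1\times T$. Map the copies of $T$ in the grid by general deformations of the section, and the copies of $\Gamma_1$ by teeth through the required general points. The pull-back of $T_{W/T}$ has $H^1=0$. So the map deforms to a $T$-morphism $\gamma_0\colon\Gamma\to W$ from a general member $\Gamma$ of the linear system of the grid. The genus $g$ of $\Gamma$ and $\deg\gamma_0^*\Sigma$ do not depend on the teeth. There is a point $z_0\in\Gamma$, \'etale over $o$, which maps to a general point of $G$. Finally, the least degree of a quotient line bundle of $\gamma_0^*\cT$ tends to $\infty$ with the positivity of the teeth. Indeed, a line subbundle of the dual specialises to a rank one subsheaf on the grid. Its degree is bounded from above on the sections, and is very negative on the teeth.

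Put $L=\gamma_0^*\cL$ and $b=\lceil\deg L/(2g+1)\rceil$. We can make $b$ arbitrarily large. Below, $O(1)$ denotes a quantity bounded independently of $b$, for fixed $l$.

\textit{Step} 3. We construct a valuation on a space of curves. Regard $\gamma_0$ as a section of the torsor twisted by $L$, and trivialise $L$ near $z_0$ by $u(\gamma_0)$. Consider the sections $\gamma$ which agree with $\gamma_0$ on the finite scheme $\gamma_0^*\Sigma$ away from $z_0$, and have $u\equiv1$ modulo $t^l$ at $z_0$. Let $M$ be a small neighbourhood of $\gamma_0$ in their parameter space, and henceforth let $\gamma$ be its generic member. The tangent space of $M$ is $H^0(\cT')$ for a subsheaf $\cT'\subset\gamma^*\cT$ of colength $O(1)$, so
\begin{align*}
\deg\cT'\ge(2g+1)bA_1-O(1).
\end{align*}
Take general points $z_1,\ldots,z_{2g+1}\in\Gamma$ with sum $D$. For large $b$ we have $H^1(\cT'(-D))=0$ on $M$. Hence $M$ is smooth, and the values of $x,u$ at the points of $D$ are algebraically independent. The zeros and poles of $\sigma$ on $(\det\cT')^m$ lie at $\kappa$-points of $\Gamma$, and its order at $z_0$ is at most $m(A(p)+l)$.

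Choose bases of $H^0(L^{w_\alpha})$ and $H^0(L)$ adapted to the filtrations by the order of vanishing along $D$. The coefficients $c_\mu$ of $y_\alpha(\gamma)$ and $u(\gamma)$ generate $\kappa(M)$. Let $e_\mu$ be the order along $D$ of the corresponding basis vector. It is at most $bw_\alpha$ for $y_\alpha$, and at most $b$ for $u$. With a new variable $\pi$, set
\begin{align*}
S:=\kappa[\pi,\pi^{e_\mu}c_\mu]\subset\kappa(M)(\pi).
\end{align*}
Choose a minimal prime over $\pi S$ contained in the centre of the $\pi$-adic valuation, and a divisor above it on the normalisation. Let $\nu$ be its valuation, with $\nu(\pi)=1$, and $\cO_\nu$ the completed valuation ring. By the choice of the prime, the values of $x,u$ along $D$ have independent residues, and each $J(\gamma(z_i))$, $i\ge1$, is a unit.

For $i\ge1$, let $\nu_i$ be the Gauss valuation of the closed disc about $z_i$ on which a local parameter has value at least one. Let $\nu_\Gamma$ be the valuation of the special fibre of $\Gamma\times\Spec\cO_\nu$. For any coefficients $c_\mu$, the section which they define has $\min_i\nu_i=\min_\mu(\nu(c_\mu)+e_\mu)$.

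Let $\cD$ be the $\cO_\nu$-module of those sections of $\cT'$ whose $(y,u)$-components have $\nu_i\ge0$ for all $i$. They are the derivations over $\kappa(\pi)$ which map $S$ into $\cO_\nu$. Extend the values of $x,u$ along $D$ to elements $\zeta_1,\ldots,\zeta_{\dim M}$ of $S$ with independent residues. The completed field is finite over $\kappa(\zeta)((\pi))$. Hence the $\partial/\partial\zeta_\mu$ act coefficientwise on Puiseux series in $\pi$, and they form a basis of $\cD$. Thus \emph{every element of $\cD$ is a bounded derivation}, and its $(x,u)$-components can be given arbitrary integral values along $D$.

\textit{Step} 4. We find elements of $\cD$ with large determinant. The elements of $\cD$ which vanish along $D$ form a saturated submodule of rank at least $(2g+1)bA_1-O(1)$. On the $i$-th disc, the $(x,u)$-components of an element of $\cD$ reduce to a vector of polynomials in one variable. This vector determines the reductions of the other components, since $\nu_i(J)=0$. So for some $i$, the elements vanishing along $D-z_i$ reduce to a space $V$ of such vectors with $\dim V\ge bA_1-O(1)$. Their values at $z_i$ span.

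The space $V$ generates a bundle of rank $n+1$ on the projective line, of degree at least $\dim V-n-1$. The determinant of $n+1$ general elements of $V$ therefore has at least that many zeros on the affine line outside the zeros of the reduction of $\tau_x$. Lift them to a row $\Xi$ of elements of $\cD$ vanishing along $D-z_i$. Then $\nu_i(\delta(\Xi))=0$, and $\delta(\Xi)$ has at least $mbA_1-O(1)$ zeros in the $i$-th disc. It has no pole specialising to $z_i$. Hence $\nu_\Gamma(\delta(\Xi))\le-mbA_1+O(1)$.

Now act on $\gamma$ by $\pi^b\in\bG_m$, and denote the new coordinates and the new $\delta$ by a sharp. The bounds on $e_\mu$ show that $y^\sharp$ and $u^\sharp$ have coefficients in $\cO_\nu$, and we have
\begin{align*}
\nu_\Gamma(\delta^\sharp(\Xi))\le O(1).
\end{align*}

We next divide out the zeros which specialise to $z_0$. Let $\Lambda$ be the local ring of $\Gamma\times\Spec\cO_\nu$ at the closed point $z_0$; it is regular of dimension two. Consider the sections of $\cT'$ over $\Lambda[\pi^{-1}]$ whose coefficients with respect to $\Xi$ have $\nu_\Gamma\ge0$. They form a reflexive, hence free, $\Lambda$-module. Let $\Xi_0$ be a basis and write $\Xi=\Xi_0Q$, where $Q$ is a matrix over $\Lambda$ with $\nu_\Gamma(\det Q)=0$. Let $H$ be the divisor of $\det Q$ on $\Spec\Lambda$, which is finite over $\cO_\nu$.

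Since $H^1(\cO_\Gamma(D-z_i-z_0))=0$, there is a matrix $Q'$ of sections of $\cO(H+D-z_i)$ on $\Gamma\times\Spec\cO_\nu$ such that $Q'-Q^{-1}$ has entries in $t\Lambda$. The sections $\Xi':=\pi\Xi Q'$ are regular everywhere. They lie in $\cD$, because $Q'$ has value at least $-1$ at each $\nu_1,\ldots,\nu_{2g+1}$. Near $z_0$ they equal $\pi\Xi_0$ times an invertible matrix over $\Lambda$. Let $\partial$ denote the corresponding derivations. Expanding at $z_0$, we get
\begin{align}\label{eqn:determinant}
t^{m(A(p)+l)}\tau_x(y^\sharp,u^\sharp)=h\cdot\det(\partial x^\sharp,\partial u^\sharp)^m,\qquad h\in\pi^{-\rho}\cO_\nu[[t]],
\end{align}
with a positive integer $\rho$ independent of $b$.

\textit{Step} 5. We let $l$ tend to $\infty$. For each $l$ take $b\ge l\rho$, and replace $\nu$ by $\nu/\rho$. Extend it to power series as the Gauss valuation with $\ord t=1$. Since $u^\sharp\equiv\pi^b$ modulo $t^l$, we have $\ord u^\sharp\ge l$. By (\ref{eqn:determinant}), $\ord\delta^\sharp(\Xi')\le m(A(p)+l)+1$. The order of $\theta$ does not depend on $l$. So (\ref{eqn:plt}) shows that $J(y^\sharp,u^\sharp)$ has a coefficient whose index and value are bounded independently of $l$.

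Let $\lambda$ be the limit of the valued fields of fractions of $\cO_\nu$. The coefficientwise limit of $(y^\sharp,u^\sharp)$ is an arc $(q,0)$ of the original $\cU$, with $q\in\lambda[[t]]^N$. It has $J(q)\neq0$ and $\ord f_j(q)\ge\ord f_j(p)$. The derivations are bounded, so they pass to $\lambda$. Each $\partial u^\sharp$ lies in $t^l\cO_\nu[[t]]$. Expand the determinant in (\ref{eqn:determinant}) along the row $\partial u^\sharp$, cancel $t^{ml}$ and take the limit. We find $n$ of the derivations for which
\begin{align*}
m\ord\det(\partial x(q))\le mA(p)+\ord\tau_x(q).
\end{align*}
Thus $q$ is a fat arc of $\Phi_0$ with $A(q)\le A(p)$, and so $a(q)\le a(p)$.
\end{proof}

With Lemmata \ref{lem:reduction} and \ref{lem:deduction}, the following argument finishes the proof of both theorems.

\begin{proof}[Proof of Proposition \ref{prp:limit}]
We use induction on $n$. If $n=0$, then $p$ is a fat arc, and its orders agree with those of almost all $p_i$. Let $n\ge1$, and let $K=\kappa((t))$ be the limit of the ground fields $K_i$.

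\textit{Case} 1: $p\notin K^N$. We may assume that $y_1(p_i)=c_i+t^es_i$ for almost all $i$, with fixed $e$, $c_i\in\kappa_i[t]$ of degree less than $e$, and a unit $s_i$ of transcendental residue. Choose the coefficient fields to contain $s_i$, and slice. The slices converge to a slice of $\Phi$. It is klt at the limit point by Lemma \ref{lem:slice}(\ref{itm:slice.klt}) for $\partial=\lim\partial/\partial s_i$ and $b=\partial p$. We conclude by induction and Lemma \ref{lem:slice}(\ref{itm:slice.arc}).

\textit{Case} 2: $p\in K^N$. We first treat systems $\Phi$ with polynomial entries, by descending induction on the local volume of the pair at $p$. This is possible by Theorem \ref{thm:known}(\ref{itm:discrete}), as the $s_j$ are fixed rational numbers. The same argument then treats all $\Phi$.

We translate $p$ to the origin and apply Lemma \ref{lem:cone}, performing approximations of these operations on $\Phi_i$ and $p_i$. They do not change $a(p_i)$. Say that an integer $e\ge0$ is \emph{allowed} by a lower change $\varphi$ over $K_i$ if the lower terms of $(\varphi\Phi_i)[t^e]$ and the point $t^{-ew}\varphi p_i$ are integral. The lower terms of $\Phi_i$ and the points $p_i$ tend to zero. So the identity allows integers $N_i$ tending to $\infty$. We consider only those $\varphi$ composed of operations whose coefficients have order at least $N_i/2$. They preserve the order of $\partial_1p_i\wedge\cdots\wedge\partial_np_i$, which bounds every allowed $e$. Let $e_i\ge N_i$ be the largest integer allowed by such a change $\varphi_i$, and put
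\begin{align*}
\Psi_i:=(\varphi_i\Phi_i)[t^{e_i}],\qquad p'_i:=t^{-e_iw}\varphi_ip_i,\qquad p':=\lim p'_i.
\end{align*}
The systems $\varphi_i\Phi_i$ still converge to $\Phi$. Hence the higher terms of $\Psi_i$ tend to zero on every polydisc of fixed radius. The entries of $\Psi_i$ converge to those of a tuple $\Psi$ such that $\Psi-\Phi_0$ has only lower terms.

We check that $\Psi$ is a deformation of $\Phi_0$. Take a homogeneous system of parameters $x$ on $C$, scaled so that each $y_\alpha$ satisfies on $C$ a homogeneous monic equation over $\kappa[[t]][x]$. For a fixed large $e$, these equations hold modulo $t$ on the locus defined by $\Psi_i[t^{-e}]$ in $\{\ord x,\ord y\ge0\}$. So this affinoid is finite over the $x$-polydisc. It carries a fat arc, so it has dimension $n$, and the projection is surjective. We take limits of points over the algebraic closures of the $K_i$. They give points of $U$ whose $x$-coordinates are Zariski dense. Thus $\dim U=n$, and $U$ is integral with graded ring $\cO(C)$. The contractions of $\tau$ vanish at these points, hence on $U$. This proves the assertion.

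By (\ref{eqn:slope}), $a(p'_i)=a(p_i)-e_ia_0$ is bounded from above. We claim that the proposition is already known for $\Psi_i$ and $p'_i$. If $p'\notin K^N$, this is Case 1. If $\Phi$ is not polynomial, it is the polynomial case. Otherwise it suffices to exclude equality in Lemma \ref{lem:rigid} at $p'$. Suppose that a lower change $\psi$ takes $\Psi$ to $\Phi_0$ and $p'$ to the origin. Approximate it by changes $\psi_i$ over $K_i$. Then the lower terms of $\psi_i\Psi_i$ and the points $\psi_ip'_i$ tend to zero. In the coordinates before magnification, the coefficients of $\psi_i$ have order at least $e_i-O(1)\ge N_i/2$. So $e_i+1$ is allowed for almost all $i$, a contradiction.

Thus $\Psi$ has a fat arc $q'$ with $a(q')\le a(p_i)-e_ia_0$ for almost all $i$. Since $e_i$ tends to $\infty$, we have $a_0=0$. Lemma \ref{lem:move} gives a fat arc $q_0$ of $\Phi_0$ with $a(q_0)\le a(q')$. By Lemma \ref{lem:cone} and (\ref{eqn:slope}), $\Phi$ has fat arcs $q$ arbitrarily close to $p$ with $a(q)=a(q_0)\le a(p_i)$. If $f_j(p)\neq0$, then $\ord f_j(q)=\ord f_{ij}(p_i)$ for $q$ close enough. If $f_j(p)=0$, then $\ord f_{ij}(p_i)$ tends to $\infty$. This gives the second inequality.
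\end{proof}

\begin{remark}
Suppose in Theorem \ref{thm:uniform} that $\hvol(x,X)$ itself is at least $\varepsilon$. By Lemma \ref{lem:bounds}, the numbers $a_E(X)$, $\ord_ED_j$ and $\ord_E\fa_j$ in (\ref{itm:bounded}) then lie in a finite subset of $m^{-1}\bZ$. So the minimal log discrepancies of these triples satisfy the ACC. No bound is imposed on the local volume of the pair, which need not even be klt; compare \cite{HLQ24}.
\end{remark}

\begin{remark}
The integer $l$ in Theorem \ref{thm:main} must depend on $I$. On $\bA^2$, the ideals $(x,y^l)$ and $(x)$ agree modulo $\fm^l$, and only the first is lc with exponent $1+1/l$. Our proof fixes the exponents, and does not cover the variant in \cite{K10} in which the expression of an $\mathbb{R}$-ideal sheaf may vary with $\fb$. The covering volume enters only through Lemma \ref{lem:bounds}, chiefly to provide a klt limit. We do not know whether it can be dispensed with.
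\end{remark}

\end{document}
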